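\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\mP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hh}{\hat{h}}
\newcommand{\hm}{\mathfrak{h}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\hcrit}{h_{\mathrm{crit}}}
\newcommand{\Mbar}{\overline{M}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\col}{col}

\title[Canonical heights for rational maps]{Lower bounds on the canonical height for rational maps, and the heights of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}\normalsize
We prove that Parshin's conjectural arithmetic Bogomolov--Miyaoka--Yau inequality implies both Silverman's lower bound on the canonical height and the Morton--Silverman uniform boundedness conjecture, for all rational maps of $\mP^1$ over number fields. So does the number field analogue of Arakelov's inequality. These results follow from an unconditional theorem, which turns many rational points of small canonical height into a curve of abnormally large Faltings height.
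\end{abstract}
\maketitle

\section{Introduction}

Let $\phi:\mP^1\to\mP^1$ be a rational map of degree $d\ge2$ over a number field $K$, with canonical height $\hh_\phi$ \cite{CS}. The zeros of $\hh_\phi$ are the preperiodic points, and only finitely many points of $\mP^1(K)$ have canonical height below a given bound. Two central conjectures ask that this finiteness be uniform in $\phi$. To state them, fix a height $h_{\mathcal M_d}$ coming from a projective embedding of the moduli space $\mathcal M_d$, write
\[\hm(\phi)=\max\{h_{\mathcal M_d}(\langle\phi\rangle),1\},\]
and let $\mathfrak R_\phi$ be the minimal resultant of $\phi$. All constants in this article may depend on the choice of $h_{\mathcal M_d}$.

\begin{conj}[Morton--Silverman \cite{MS}]\label{conj:ubc}
The number of preperiodic points of $\phi$ in $\mP^1(K)$ is bounded in terms of $d$ and $[K:\Q]$.
\end{conj}

\begin{conj}[Silverman {\cite[\S4.11]{SilADS}}]\label{conj:lang}
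There is a $c>0$ depending only on $d$ and $K$ such that
\[\hh_\phi(\alpha)\ge c\max\{\hm(\phi),\ \log\Norm_{K/\Q}\mathfrak R_\phi\}\]
for every $\alpha\in\mP^1(K)$ that is not preperiodic.
\end{conj}

For elliptic curves, the analogue of the first statement is Merel's theorem \cite{Merel}. The analogue of the second is a conjecture of Lang. Silverman proved it with constants depending on the number of bad places \cite{Sil81}, and Hindry and Silverman deduced it in full from Szpiro's conjecture \cite{HS}.

Dynamical bounds depending on the number of bad places were obtained for polynomials by Benedetto \cite{Benedetto}, Ingram \cite{Ingram09} and Looper \cite{Looper1}, and for rational maps by Yap \cite{Yap}, among others. In \cite{Looper1}, Looper asked for a dynamical counterpart of the Hindry--Silverman theorem. She later gave one for polynomials \cite{Looper2,Looper3}, assuming the $abcd$-conjecture, which is a form of Vojta's conjecture in arbitrarily high dimension. Unconditionally, R.~Zhang recently bounded the number of preperiodic points of $z^d+c$ over each number field when $d\ge4$ \cite{Zhang}. Over complex function fields, Ji and Xie proved uniform boundedness along one-parameter families \cite{JX}.

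In this article we treat all rational maps over number fields. As in \cite{HS}, the hypothesis is a classical inequality between the invariants of a curve, and it involves no exceptional set.

For a number field $L$, let $\Delta(L)=[L:\Q]^{-1}\log|\mathrm{Disc}\,L|$. For a finite set $S$ of finite places of $L$, let $\rad(S)=[L:\Q]^{-1}\sum_{v\in S}\log Nv$. If $X/L$ is a smooth projective curve of genus $g\ge2$ with semistable reduction, we write $\rad(X/L)$ for $\rad$ of its set of bad places. We also write $h_F(X)$ for the Faltings height of its Jacobian, $\omega^2(X)$ for the Arakelov self-intersection of its dualizing sheaf, and $\delta(X)=\delta_{\mathrm{fin}}(X)+\delta_\infty(X)$ for its discriminant, including Faltings's archimedean terms \cite{Fal84}. These three invariants are normalized by dividing by $[L:\Q]$.

\begin{conj}[Parshin's inequality]\label{conj:P}
There are absolute constants $a_1,a_2>0$, and constants $b$ depending on $g$ and $[L:\Q]$, such that
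\[\omega^2(X)\le a_1(2g-2)\Delta(L)+a_2\,\delta(X)+b.\]
\end{conj}

\begin{conj}[Arakelov's inequality over number fields]\label{conj:A}
There is an absolute constant $a>0$, and constants $b$ depending on $g$ and $[L:\Q]$, such that
\[h_F(X)\le a\,g\,\bigl(\Delta(L)+\rad(X/L)\bigr)+b.\]
\end{conj}

Both conjectures are open. The first transcribes the Bogomolov--Miyaoka--Yau inequality, in which $(a_1,a_2)=(1,3)$; see \cite{Parshin}, \cite{MB90} and \cite[Ch.~VII]{LangNT}. The second transcribes Arakelov's inequality \cite{Arakelov,Deligne}, in which $a=1/2$. It is a form of the height conjecture of Frey \cite{Frey} and Hindry \cite{Hindry}, with the dependence on $g$ prescribed by the geometric case.

\begin{thm}\label{thm:main}
Assume either Conjecture \ref{conj:P} or Conjecture \ref{conj:A}. Then Conjectures \ref{conj:ubc} and \ref{conj:lang} hold for all $d\ge2$ and all number fields. Moreover, for all $d\ge2$ and $D\ge1$ there are $\epsilon>0$ and $N$ such that
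\begin{equation}\label{eqn:main}
\#\{\alpha\in\mP^1(K)\mid \hh_\phi(\alpha)\le\epsilon\,\hm(\phi)\}\le N
\end{equation}
whenever $[K:\Q]\le D$ and $\phi\in K(z)$ is a map of degree $d$ that is not a Latt\`es map.
\end{thm}

Theorem \ref{thm:main} rests on the following result, which is unconditional.

\begin{thm}\label{thm:curve}
Let $d\ge2$ and $D\ge1$. There is a $c=c(d,D)>0$ with the following property. Let $q$ be a prime that is sufficiently large in terms of $d$, and let $g=(q-1)(q-2)/2$. Then there are $\epsilon>0$, $N$ and $\hm_0$, depending only on $d,D,q$, such that if \eqref{eqn:main} fails for a non-Latt\`es map $\phi\in K(z)$ of degree $d$ with $[K:\Q]\le D$ and $\hm(\phi)\ge\hm_0$, there is a semistable curve $X/L$ of genus $g$ with $[L:\Q]\le15^{4g^2}D$ and
\begin{equation}\label{eqn:curve}
h_F(X)\ge c\,g\log g\,\bigl(\hm(\phi)+\Delta(L)+\rad(X/L)\bigr),\qquad \delta(X)\le\frac{40}{g}\,h_F(X).
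\end{equation}
\end{thm}

Thus, for given $d$ and $D$, the proof of \eqref{eqn:main} uses the conjectures in a single genus, and it would tolerate $a$ or $a_1$ growing like $o(\log g)$. Some control of the dependence on $g$ is essential to the argument. In particular, we do not obtain Theorem \ref{thm:main} from the $abc$-conjecture alone.

The curve $X$ is a cyclic cover of degree $q$ of $\mP^1$, branched at $q$ of the small points. To see why its height is large, suppose that $\phi$ has very many small rational points. These are nearly equidistributed at all places simultaneously, in an averaged sense. This has two consequences. First, they rarely collide at places of good reduction, so a typical $q$-tuple has radical $O(\hm(\phi))$, with an implied constant independent of $q$. Second, the expansion of $\phi^k$ at a typical small point, summed over all places, is at least about $k$ times the critical height of $\phi$. By a theorem of Ingram \cite{Ingram18}, this is $\gg k\,\hm(\phi)$.

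A map of degree $d^k$ can expand a disk to macroscopic size in only $O(d^k)$ disjoint locations. Once $q\ge kd^k$, expansion therefore forces most of the $q$ points to have a very close neighbor. The neighbor varies with the place, so no single cross-ratio detects this. It is detected by the cotangent classes $\psi_i$ on $\Mbar_{0,q}$, and these classes control the Faltings height of the cover.

The energy estimates come from \cite{BR06,BR} and \cite{FRL}. Their use across all places at once, uniformly in the map, follows the strategy of \cite{Looper2,Looper3}. Arakelov-type inequalities were applied to small points on abelian varieties in \cite{LY} and \cite{GG}. The growth that we exploit is an arithmetic relative of the superlinear genus growth that Ji and Xie derive from bifurcations \cite{JX}.

\section{Background}

Let $M_K$ be the set of places of $K$, with absolute values extending the usual ones on $\Q$, and put $n_v=[K_v:\Q_v]/[K:\Q]$. Set $\chi_v=1$ if $v$ is archimedean and $\chi_v=0$ otherwise, so that $\sum_v n_v\chi_v=1$. On $\C_v^2$, let $\|\cdot\|_v$ be the Euclidean norm if $\chi_v=1$, and the maximum norm otherwise. For $x,y\in\mP^1(\C_v)$ with lifts $\tilde x,\tilde y\in\C_v^2$, the chordal distance is
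\[[x,y]_v=\frac{|\tilde x\wedge\tilde y|_v}{\|\tilde x\|_v\|\tilde y\|_v}\le1.\]
We use the height $h(x)=\sum_v n_v\log\|\tilde x\|_v$ on $\mP^1$. For $x\ne y$, the product formula gives
\begin{equation}\label{eqn:liouville}
-\sum_v n_v\log[x,y]_v=h(x)+h(y).
\end{equation}
Throughout, $C$ denotes a positive constant depending only on $d$, whose value may change from one occurrence to the next.

Let $f\in K(z)$ have degree $d$ and homogeneous lift $F$ over $K$. Write $|F|_v$ for the largest absolute value of a coefficient of $F$, and $h(f)=\sum_v n_v\log|F|_v$. Fix $C_0=C_0(d)\ge1$ so large that
\[\lambda_v=\log\frac{|F|_v^{2d}}{|\Res F|_v}+C_0\chi_v\]
always satisfies $\lambda_v\ge\chi_v$. Then $\lambda_v=0$ exactly at the finite places of good reduction. Put
\[H=H(f)=\sum_v n_v\lambda_v=2d\,h(f)+C_0.\]
The standard resultant estimate says that
\begin{equation}\label{eqn:resultant}
u_{0,v}(x):=\log\frac{\|F(\tilde x)\|_v}{|F|_v\|\tilde x\|_v^d}\qquad\text{satisfies}\qquad|u_{0,v}|\le C\lambda_v.
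\end{equation}
Define
\[u_v=\sum_{j\ge0}d^{-j-1}u_{0,v}\circ f^j,\qquad \rho_v=\frac1{d(d-1)}\log\frac{|F|_v^{2d}}{|\Res F|_v}.\]
Both are at most $C\lambda_v$ in absolute value. The escape-rate function of $F$ is
\[G_v(\tilde x)=\lim_{n\to\infty}d^{-n}\log\|F^n(\tilde x)\|_v=\log\|\tilde x\|_v+u_v(x)+\frac{\log|F|_v}{d-1},\]
and $\hh_f(x)=\sum_v n_vG_v(\tilde x)$. In particular,
\begin{equation}\label{eqn:htdiff}
|\hh_f-h|\le CH.
\end{equation}
The Arakelov--Green function of $f$ is
\begin{equation}\label{eqn:green}
\begin{split}
\gamma_v(x,y)&=-\log|\tilde x\wedge\tilde y|_v+G_v(\tilde x)+G_v(\tilde y)-\frac{\log|\Res F|_v}{d(d-1)}\\
&=-\log[x,y]_v+u_v(x)+u_v(y)+\rho_v.
\end{split}
\end{equation}
For distinct $x,y\in\mP^1(K)$ it satisfies
\begin{equation}\label{eqn:greensum}
\sum_v n_v\gamma_v(x,y)=\hh_f(x)+\hh_f(y).
\end{equation}

Let $\mathsf P_v$ be the Berkovich projective line over $\C_v$, understood to be $\mP^1(\C)$ when $v$ is archimedean. The function $u_v$ extends continuously to $\mathsf P_v$, and $[\cdot,\cdot]_v$ extends as the spherical Hsia kernel. Let $\mu_v$ be the equilibrium measure of $f$ on $\mathsf P_v$.

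\begin{lem}[\cite{BR06}, {\cite[\S10.2]{BR}}]\label{lem:potential}
For every $x\in\mathsf P_v$, we have $\int\gamma_v(x,y)\,d\mu_v(y)=0$.
\end{lem}

The critical height $\hcrit(f)$ is the sum of $\hh_f$ over the $2d-2$ critical points of $f$, counted with multiplicity. It is invariant under conjugation.

\begin{thm}[Ingram \cite{Ingram18}]\label{thm:ingram}
If $f$ is not a Latt\`es map, then $\hcrit(f)\ge C^{-1}\hm(f)-C$.
\end{thm}

Finally, three rational points of small canonical height give an efficient coordinate over $K$.

\begin{lem}\label{lem:normal}
Let $x_1,x_2,x_3\in\mP^1(K)$ be distinct, and let $f\in K(z)$ be the conjugate of $\phi\in K(z)$ obtained by moving these points to $0,1,\infty$. Then
\[C^{-1}\hm(\phi)\le H(f)\le C\bigl(\hm(\phi)+\max_i\hh_\phi(x_i)\bigr).\]
\end{lem}

\begin{proof}
The first inequality holds because $\mathrm{Rat}_d\to\mathcal M_d$ is a morphism. By \cite[Lemma 6.32]{SilMod}, $\phi$ has a conjugate $f_0$ over $\overline\Q$ with $H(f_0)\le C\hm(\phi)$. By \eqref{eqn:htdiff}, the point corresponding to $x_i$ in the coordinate of $f_0$ has height at most $\hh_\phi(x_i)+C\hm(\phi)$. The M\"obius transformation taking these three points to $0,1,\infty$ thus has height at most $C(\hm(\phi)+\max_i\hh_\phi(x_i))$. It conjugates $f_0$ to $f$, which gives the second inequality.
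\end{proof}

\section{Local height bounds}

In this section we fix a place $v$, archimedean or not, and omit it from the notation. We begin with a modulus of continuity for $u$ that is uniform in $f$ and $v$.

\begin{lem}\label{lem:osc}
There is a $C_1=C_1(d)\ge1$ such that $[f(x),f(y)]\le e^{C_1\lambda}[x,y]$ for all $x,y\in\mP^1(\C_v)$. If $J\ge1$ is an integer and $[x,y]\le e^{-2C_1J\lambda}$, then
\[|u(x)-u(y)|\le Cd^{-J}\lambda+\chi.\]
\end{lem}

\begin{proof}
Choose lifts of norm $1$ with $\|\tilde x-\tilde y\|\le2^{\chi}[x,y]$. By \eqref{eqn:resultant}, for a suitable $C_1\ge1$ we have
\begin{equation}\label{eqn:lip}
\|F(\tilde x)-F(\tilde y)\|\le e^{C_1\lambda}[x,y]\,\|F(\tilde x)\|.
\end{equation}
This gives the first claim. The second is trivial if $\lambda=0$, so assume $\lambda>0$. For $j<J$ we have $e^{C_1\lambda}[f^j(x),f^j(y)]\le e^{-\lambda}$. This number is less than $1$, and at most $1/e$ when $v$ is archimedean. Hence \eqref{eqn:lip} gives $|u_0(f^j(x))-u_0(f^j(y))|\le\chi$ for $j<J$. The terms with $j\ge J$ in the series for $u$ contribute at most $Cd^{-J}\lambda$.
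\end{proof}

Fix $J\ge1$ and put $T=2C_1J\lambda$. We truncate the logarithmic kernel by setting
\[\kappa(x,y)=\begin{cases}\min\{-\log[x,y],T\}&\text{if }\chi=0,\\[4pt]-\dfrac12\log\dfrac{[x,y]^2+e^{-2T}}{1+e^{-2T}}&\text{if }\chi=1.\end{cases}\]
In both cases,
\begin{equation}\label{eqn:kappa}
0\le\kappa(x,y)\le-\log[x,y],\qquad\bigl|\kappa(x,y)-\min\{-\log[x,y],T\}\bigr|\le\chi.
\end{equation}
Put
\[\gamma^J(x,y)=\kappa(x,y)+u(x)+u(y)+\rho,\]
so that
\begin{equation}\label{eqn:gammaJ}
-C\lambda\le\gamma^J\le CJ\lambda\qquad\text{and}\qquad\gamma^J\le\gamma.
\end{equation}
Let $\nu_x$ denote the unit point mass at $x\in\mP^1(\C_v)$. On the real span of $\mu$ and the measures $\nu_x$, define $\langle\sigma,\tau\rangle=\iint\kappa\,d\sigma\,d\tau$.

\begin{prop}\label{prop:psd}
The form $\langle\cdot,\cdot\rangle$ is positive semidefinite, and for all $x,y\in\mP^1(\C_v)$,
\[\bigl|\langle\nu_x-\mu,\nu_y-\mu\rangle-\gamma^J(x,y)\bigr|\le C(d^{-J}\lambda+\chi).\]
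\end{prop}

\begin{proof}
If $\lambda=0$, then $\kappa$ and $\gamma^J$ vanish, so assume $\lambda>0$. When $v$ is non-archimedean,
\[\langle\sigma,\sigma\rangle=\int_0^T\sum_U\sigma(U)^2\,dt\ge0,\]
where $U$ runs over the pairwise disjoint closed Berkovich disks of chordal radius $e^{-t}$. When $v$ is archimedean, $1-[x,y]^2$ is the trace of the product of the orthogonal projections onto the lines $x$ and $y$. It is therefore a positive semidefinite kernel, as are its powers. So is
\[\kappa(x,y)=\sum_{n\ge1}\frac1{2n}\left(\frac{1-[x,y]^2}{1+e^{-2T}}\right)^n.\]

Write $w=d^{-J}\lambda+\chi$ and $\bar u=\int u\,d\mu$. We claim that
\begin{equation}\label{eqn:truncpot}
\left|\int\kappa(x,y)\,d\mu(y)+u(x)+\bar u+\rho\right|\le Cw\qquad\text{for all }x\in\mathsf P_v.
\end{equation}
By Lemma \ref{lem:potential}, the left side is zero if $\kappa(x,y)$ is replaced by $-\log[x,y]$.

Suppose $v$ is non-archimedean. If $x$ has chordal diameter at least $e^{-T}$, then $\kappa(x,\cdot)=-\log[x,\cdot]$. Otherwise $\kappa(x,\cdot)=-\log[x',\cdot]$, where $x'$ is the boundary point of the closed disk of radius $e^{-T}$ containing $x$. Classical points are dense in this disk, so $|u(x)-u(x')|\le Cw$ by Lemma \ref{lem:osc} and continuity. In either case \eqref{eqn:truncpot} follows.

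Suppose $v$ is archimedean. After rotating $x$ to $0$, Jensen's formula shows that the mean of $-\log[x',y]$ over the circle $[x',x]=e^{-T}$ differs from $\kappa(x,y)$ by at most an absolute constant. On that circle $|u(x')-u(x)|\le Cw$, and \eqref{eqn:truncpot} follows again.

Integrating \eqref{eqn:truncpot} gives $|\langle\mu,\mu\rangle+2\bar u+\rho|\le Cw$. Expanding $\langle\nu_x-\mu,\nu_y-\mu\rangle$ now completes the proof.
\end{proof}

Next we consider derivatives. Let $k\ge1$ and $m=d^k$, and let
\[(f^k)^\#(x)=\lim_{y\to x}\frac{[f^k(x),f^k(y)]}{[x,y]}=\frac{|\det DF^k(\tilde x)|\,\|\tilde x\|^2}{|m|\,\|F^k(\tilde x)\|^2}\]
be the spherical derivative. By Lemma \ref{lem:osc},
\begin{equation}\label{eqn:derivupper}
\log^+(f^k)^\#\le Ck\lambda.
\end{equation}
After a finite extension of $K$, we may factor $\det DF^k(\tilde x)=\prod_{j=1}^{2m-2}\tilde x\wedge\tilde c_j$ with $\tilde c_j\in K^2$. The $c_j$ are the critical points of $f^k$. Set
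\[\Lambda_v=\sum_jG_v(\tilde c_j)-\frac{2m-2}{d(d-1)}\log|\Res F|_v-\log|m|_v.\]
If $R_f$ is the ramification divisor of $f$, then that of $f^k$ is $\sum_{i<k}(f^i)^*R_f$. Pulling back by $f$ preserves the total canonical height of a divisor. Hence, by the product formula,
\begin{equation}\label{eqn:Lambda}
\sum_v n_v\Lambda_v=\sum_j\hh_f(c_j)=k\,\hcrit(f).
\end{equation}

\begin{prop}\label{prop:deriv}
There is a $C_2=C_2(d)\ge1$ such that if $J\ge C_2m$, then for all $x\in\mP^1(\C_v)$,
\[\log^+(f^k)^\#(x)\ge\Lambda-\sum_j\gamma^J(x,c_j)-C\lambda-2m\chi.\]
\end{prop}

\begin{proof}
Substituting \eqref{eqn:green} and $G\circ F^k=mG$ into the formula for $(f^k)^\#$ gives
\begin{equation}\label{eqn:derividentity}
\log(f^k)^\#(x)=\Lambda-\sum_j\gamma(x,c_j)+2u(f^k(x))-2u(x).
\end{equation}
If $[x,c_j]\ge e^{-T}$ for all $j$, then $\gamma(x,c_j)\le\gamma^J(x,c_j)+\chi$ by \eqref{eqn:kappa}, and the claim follows.

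For the remaining case, we first bound $\Lambda$. There is a point $x_0$ with $-\sum_j\log[x_0,c_j]\le m\chi$. Indeed, in the non-archimedean case we choose a residue class containing no $c_j$. In the archimedean case we use the fact that $-\log[\cdot,c_j]$ has mean $1/2$ on the sphere. Applying \eqref{eqn:derivupper} and \eqref{eqn:derividentity} at $x_0$ gives $\Lambda\le Cm\lambda$.

Now suppose that $[x,c_j]<e^{-T}$ for some $j$. By \eqref{eqn:kappa} and \eqref{eqn:gammaJ},
\[\sum_j\gamma^J(x,c_j)\ge T-\chi-Cm\lambda\ge\Lambda-\chi,\]
provided that $C_2$ is large enough. The right side of the asserted inequality is then at most $0$.
\end{proof}

The last lemma of this section converts expansion into proximity.

\begin{lem}\label{lem:neighbor}
Let $z_1,\dots,z_q\in\mP^1(\C_v)$ be distinct, where $q\ge2$, and let $r_i=\min_{j\ne i}[z_i,z_j]$. Then for all but at most $2m$ indices $i$,
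\[-\log r_i\ge\log^+(f^k)^\#(z_i)-\chi\log(2m).\]
\end{lem}

\begin{proof}
Let $Z=f^{-k}\{0,\infty\}$, so that $\#Z\le2m$. We claim that for each $x\in\mP^1(\C_v)$ there is a $\zeta\in Z$ with
\begin{equation}\label{eqn:nearzero}
[x,\zeta]\,(f^k)^\#(x)\le m^\chi.
\end{equation}
We may assume that $x\notin Z$. Precompose $f^k$ with a M\"obius isometry taking $0$ to $x$, and call the result $R$. Then $(f^k)^\#(x)\le2^{-\chi}|R'(0)/R(0)|$. The logarithmic derivative $R'(0)/R(0)$ is a sum of at most $2m$ terms $\pm1/\zeta$, where $\zeta$ runs over the finite zeros and poles of $R$ with multiplicity. Since $[0,\zeta]\le|\zeta|$, the triangle inequality gives \eqref{eqn:nearzero}.

If the asserted inequality fails for $i$, then $r_i\,(f^k)^\#(z_i)>(2m)^\chi$. By \eqref{eqn:nearzero}, some $\zeta\in Z$ then satisfies $[z_i,\zeta]<2^{-\chi}r_i$. The open disks of radius $2^{-\chi}r_i$ about the $z_i$ are pairwise disjoint, so this happens for at most $\#Z$ indices.
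\end{proof}

\section{Key Inequalities}

For distinct $x,y\in\mP^1(K)$, we measure the total expansion at $x$, and the collisions of $x$ and $y$ at good places, by
\[E_k(x)=\sum_v n_v\log^+(f^k)^\#_v(x),\qquad\col(x,y)=-\sum_{\lambda_v=0}n_v\log[x,y]_v.\]
Both quantities are non-negative and unchanged by extensions of $K$. By \eqref{eqn:derivupper}, we have $E_k\le CkH$. In what follows, it is important that $C$ is independent of $k$.

\begin{prop}\label{prop:equi}
Let $k\ge1$ and $0<\theta\le1$. There is an $M=M(d,k,\theta)\ge2$ with the following property. If $H\ge M$, and $\Sigma\subset\mP^1(K)$ is a set of $N\ge M$ points with $\hh_f\le H/M$, then
\[\frac1N\sum_{x\in\Sigma}E_k(x)\ge k\,\hcrit(f)-CH\qquad\text{and}\qquad\frac1{N^2}\sum_{x\ne y\in\Sigma}\col(x,y)\le\theta H.\]
\end{prop}

\begin{proof}
We may assume that the $\tilde c_j$ are defined over $K$. Let $J\ge C_2m$ be an integer to be chosen, and put $M=Jd^J$. Let $\nu$ be the uniform probability measure on $\Sigma$, and set
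\[I_v=\langle\nu-\mu_v,\nu-\mu_v\rangle_v\ge0,\qquad A_v=\frac1{N^2}\sum_{x\ne y\in\Sigma}\gamma_v(x,y).\]
By \eqref{eqn:greensum}, we have $\sum_v n_vA_v\le2H/M$. By Proposition \ref{prop:psd} and \eqref{eqn:gammaJ},
\[I_v\le A_v+CJ\lambda_v/N+C(d^{-J}\lambda_v+\chi_v).\]
We sum this over the places with $\lambda_v>0$. At the other places, $I_v=0$ and $\gamma_v(x,y)=-\log[x,y]_v$. Since $N,H\ge Jd^J$, we obtain
\begin{equation}\label{eqn:energy}
\sum_v n_vI_v+\frac1{N^2}\sum_{x\ne y\in\Sigma}\col(x,y)\le Cd^{-J}H.
\end{equation}

Let $c_j$ be a critical point of $f^k$. By Proposition \ref{prop:psd} and \eqref{eqn:gammaJ}, we have $\langle\nu_{c_j}-\mu_v,\nu_{c_j}-\mu_v\rangle_v\le CJ\lambda_v$. The Cauchy--Schwarz inequality for $\langle\cdot,\cdot\rangle_v$ therefore gives
\[\frac1N\sum_{x\in\Sigma}\gamma_v^J(x,c_j)\le(CJ\lambda_vI_v)^{1/2}+C(d^{-J}\lambda_v+\chi_v).\]
Applying the Cauchy--Schwarz inequality again, now to the sum over $v$, and using \eqref{eqn:energy}, we find
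\[\sum_v n_v\,\frac1N\sum_{x\in\Sigma}\gamma_v^J(x,c_j)\le C(Jd^{-J})^{1/2}H.\]
Proposition \ref{prop:deriv} and \eqref{eqn:Lambda} now yield
\[\frac1N\sum_{x\in\Sigma}E_k(x)\ge k\,\hcrit(f)-Cm(Jd^{-J})^{1/2}H-CH-2m.\]
Note that $2m\le M\le H$. It remains to choose $J$ so large that $m(Jd^{-J})^{1/2}\le1$ and the right side of \eqref{eqn:energy} is at most $\theta H$.
\end{proof}

Let $\z=(z_1,\dots,z_q)$ be a tuple of $q\ge4$ distinct points of $\mP^1(K)$. Let $S(\z)$ be the set of finite places of $K$ at which two of the $z_i$ have the same reduction. For each $i$, form the point of projective space
\[P_i=\left(\frac{\tilde z_j\wedge\tilde z_l}{(\tilde z_i\wedge\tilde z_j)(\tilde z_i\wedge\tilde z_l)}\right)_{j,l\ne i},\]
and, using the usual Weil height, define
\[\psi(\z)=\frac1q\sum_{i=1}^qh(P_i).\]
In a coordinate with $z_i=\infty$, the entries of $P_i$ are the differences $z_j-z_l$. For $q=4$, the number $\psi(\z)$ is the height of an $abc$-triple supported on $S(\z)$. The next proposition produces tuples for which $\psi(\z)$ is much larger than $\rad(S(\z))$.

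\begin{prop}\label{prop:tuple}
Let $q\ge4$ and $k\ge1$ satisfy $kd^k\le q$. There is an $M=M(d,q)$ with the following property. If $H\ge M$, then any set $\Sigma\subset\mP^1(K)$ of at least $M$ points with $\hh_f\le H/M$ contains distinct points $z_1,\dots,z_q$ such that
\[\psi(\z)\ge k\,\hcrit(f)-CH\qquad\text{and}\qquad\rad(S(\z))\le CH.\]
\end{prop}

\begin{proof}
Take $M\ge2q$ large enough that Proposition \ref{prop:equi} applies with $\theta=1/(kq^2)$. Choose a $q$-tuple of distinct points of $\Sigma$ uniformly at random. The expected value of $\sum_{i<j}\col(z_i,z_j)$ is at most $q^2\theta H=H/k$. Hence some tuple satisfies
\[\frac1q\sum_iE_k(z_i)-k\sum_{i<j}\col(z_i,z_j)\ge k\,\hcrit(f)-CH.\]
Since $E_k\le CkH$ and $\hcrit(f)\ge0$, this implies both
\begin{equation}\label{eqn:selected}
\frac1q\sum_iE_k(z_i)\ge k\,\hcrit(f)-CH\qquad\text{and}\qquad\sum_{i<j}\col(z_i,z_j)\le CH.
\end{equation}

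The map $f$ and the points $z_i$ are defined over $K$. Thus each $v\in S(\z)$ contributes at least $[K:\Q]^{-1}\log Nv$ to $H$ if $\lambda_v>0$, and at least that much to $\sum_{i<j}\col(z_i,z_j)$ if $\lambda_v=0$. This proves that $\rad(S(\z))\le CH$.

Let $r_{i,v}=\min_{j\ne i}[z_i,z_j]_v$. We apply Lemma \ref{lem:neighbor} at each place, and use \eqref{eqn:derivupper} for the exceptional indices. Since $mk\le q$ and $H\ge2q$, \eqref{eqn:selected} gives
\begin{equation}\label{eqn:neighbors}
\begin{split}
-\frac1q\sum_i\sum_v n_v\log r_{i,v}&\ge\frac1q\sum_iE_k(z_i)-\frac{2m}q\,CkH-\log(2m)\\
&\ge k\,\hcrit(f)-CH.
\end{split}
\end{equation}

Fix $i$, together with two distinct indices $a,b\ne i$. Given $v$, choose $j$ with $[z_i,z_j]_v=r_{i,v}$. By the triangle inequality, there is an $l\in\{a,b\}$ with $[z_j,z_l]_v\ge2^{-\chi_v}[z_a,z_b]_v$. The $(j,l)$ entry of $P_i$ then has absolute value
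\[\frac{[z_j,z_l]_v}{[z_i,z_j]_v\,[z_i,z_l]_v\,\|\tilde z_i\|_v^2}\ge\frac{2^{-\chi_v}[z_a,z_b]_v}{r_{i,v}\,\|\tilde z_i\|_v^2}.\]
Taking logarithms, summing over $v$ and using \eqref{eqn:liouville}, we get
\[h(P_i)\ge-\sum_v n_v\log r_{i,v}-h(z_a)-h(z_b)-2h(z_i)-\log2.\]
Every point of $\Sigma$ has height at most $CH$, by \eqref{eqn:htdiff}. Averaging over $i$ and applying \eqref{eqn:neighbors} completes the proof.
\end{proof}

\section{Heights of cyclic covers}

Let $q\ge5$ be prime, and let $\z$ be a $q$-tuple of distinct points of $\mP^1(K)$. Let $w_i$ be the image of $z_i$ under the M\"obius transformation taking $z_1,z_2,z_q$ to $0,1,\infty$. We write $X_\z$ for the smooth projective curve
\[y^q=\prod_{i=1}^{q-1}(x-w_i).\]
It is a cyclic cover of $\mP^1$ with the same local monodromy at each of its $q$ branch points, and it has genus $g=(q-1)(q-2)/2$. Let $m_\infty(\z)$ be the maximum of $\log^+|t|_v$, where $v$ runs over the archimedean places and $t$ over the cross-ratios of four of the $z_i$.

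We will use the following standard facts. Let $\psi_1,\dots,\psi_q$ be the cotangent classes on $\Mbar_{0,q}$, and let $\Psi=\sum_i\psi_i$. Let $\partial=\sum_{2\le i\le q/2}\partial_i$ be the boundary, where $\partial_i$ parametrizes curves with a node splitting off $i$ marked points. Then
\begin{equation}\label{eqn:Psi}
\Psi\sim_\Q\sum_{2\le i\le q/2}\frac{i(q-i)}{q-1}\,\partial_i;
\end{equation}
see \cite[Ch.~XVII]{ACG}. By Kapranov's theorem \cite{Kapranov}, the map $\z\mapsto P_i$ extends to a morphism on $\Mbar_{0,q}$ that pulls $\mathcal O(1)$ back to $\psi_i$. Hence
\begin{equation}\label{eqn:hPsi}
h_\Psi(\z)=q\,\psi(\z)+O_q(1).
\end{equation}
Finally, Faltings's delta invariant grows at most logarithmically near the boundary of $\Mbar_g(\C)$. That is, on $M_g(\C)$ it is at most a constant times $1+\ell$, where $\ell\ge0$ is a Weil function for the boundary divisor \cite{Fal21}; see also \cite{deJong,Yuan}.

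\begin{prop}\label{prop:cover}
Let $[K:\Q]\le D$. There is a constant $B=B(q,D)\ge1$, and an extension $L/K$ of degree at most $15^{4g^2}$ over which $X=X_\z$ is semistable, such that
\begin{align}
\Delta(L)+\rad(X/L)&\le\Delta(K)+2\rad(S(\z))+B,\label{eqn:covera}\\
h_F(X)&\ge\frac g{18}\,\psi(\z)-B,\label{eqn:coverb}\\
\delta(X)&\le\psi(\z)+B\,(1+m_\infty(\z)).\label{eqn:coverc}
\end{align}
\end{prop}

\begin{proof}
At a finite place $v\notin S(\z)$, the numbers $w_1,\dots,w_{q-1}$ are integral and have distinct reductions. So $X$ has good reduction outside $S(\z)$ and the places above $q$. Let $L$ be generated over $K$ by the $15$-torsion of the Jacobian. Then $X/L$ is semistable by Raynaud's criterion, and $L/K$ is unramified at the finite places outside $S(\z)$ that do not divide $15q$. At a place $w$ with ramification index $e$, the different has exponent at most $e-1+\mathrm{ord}_w(e)$. This gives $\Delta(L)\le\Delta(K)+\rad(S(\z))+O_{q,D}(1)$. As $\rad(X/L)\le\rad(S(\z))+\log q$, we obtain \eqref{eqn:covera}.

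Next we compute the Hodge class of the family $X_\z$; formulas of this kind appear in \cite{Fedorchuk}. The space of admissible covers is proper \cite{HM,ACV}. Hence there is a normal projective variety $Y$ over a number field, with a surjection $Y\to\Mbar_{0,q}$, over which the $X_\z$ extend to a family of admissible cyclic covers $\pi:\mathcal X\to\mathcal P$. Here $\mathcal P\to Y$ is the pullback of the universal curve, with sections $\sigma_1,\dots,\sigma_q$. We keep the notation $\psi_i,\Psi,\partial$ for the pullbacks to $Y$.

A node of a fiber of $\mathcal P$ splits off $i$ marked points, with $0<i<q$. Since $q$ is prime, the monodromy around the node generates the covering group. So exactly one node of $\mathcal X$ lies above it, and if that node has local equation $xy=t$, the node below has equation $x'y'=t^q$. Each component of a fiber of $\mathcal X$ is totally ramified over at least three points, and thus has genus at least $2$. Therefore $\mathcal X\to Y$ is a family of stable curves of compact type, and the boundary of $\Mbar_g$ pulls back to $\partial/q$.

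By the Riemann--Hurwitz formula,
\[\omega_{\mathcal X/Y}\sim_\Q\pi^*\Bigl(\omega_{\mathcal P/Y}+(1-q^{-1})\sum_i\sigma_i\Bigr).\]
As classes on $Y$, we have $\omega_{\mathcal P/Y}^2=-\partial$ and $\omega_{\mathcal P/Y}\cdot\sigma_i=-\sigma_i^2=\psi_i$, while distinct sections are disjoint. Hence $\omega_{\mathcal X/Y}^2=q\bigl((1-q^{-2})\Psi-\partial\bigr)$. Mumford's relation then shows that the Hodge class $\boldsymbol\lambda$ satisfies
\begin{equation}\label{eqn:hodge}
12\boldsymbol\lambda\sim_\Q\omega_{\mathcal X/Y}^2+\frac\partial q\sim_\Q\frac{q^2-1}q\,(\Psi-\partial).
\end{equation}

Since $\Mbar_g$ is proper over $\mathbb Z$, we may replace $Y$ by a cover and assume that $\mathcal X$ extends to a stable curve over a projective integral model of $Y$. The Jacobians form an abelian scheme over $Y$, so the Faltings metric on $\boldsymbol\lambda$ is continuous. Thus $h_F(X)$ is a Weil height for $\boldsymbol\lambda$, evaluated at a point of $Y$ above $\z$. Likewise, $\delta_{\mathrm{fin}}(X)$ is the non-archimedean part of a Weil height for the effective divisor $\partial/q$. Consequently,
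\[h_F(X)=\frac{q^2-1}{12q}\bigl(h_\Psi(\z)-h_\partial(\z)\bigr)+O_q(1),\qquad\delta_{\mathrm{fin}}(X)\le\frac1q\,h_\partial(\z)+O_q(1).\]
The coefficients in \eqref{eqn:Psi} are at least $3/2$, and $\z$ does not lie on the boundary. Hence $h_\partial(\z)\le\frac23h_\Psi(\z)+O_q(1)$. Together with \eqref{eqn:hPsi}, this gives
\[h_F(X)\ge\frac{q^2-1}{36}\,\psi(\z)-O_q(1),\qquad\delta_{\mathrm{fin}}(X)\le\psi(\z)+O_q(1).\]
As $q^2-1\ge2g$, we have proved \eqref{eqn:coverb}.

The boundary of $\Mbar_{0,q}$ is the union of the polar divisors of the cross-ratios. Its archimedean Weil functions at $\z$ are therefore $O_q(1+m_\infty(\z))$. By the growth estimate recalled above, $\delta_\infty(X)$ has an upper bound of the same form. This proves \eqref{eqn:coverc}.
\end{proof}

\section{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{thm:curve}]
We take $\epsilon\le1$ and $N\ge3$. Suppose that \eqref{eqn:main} fails, and let $\Sigma_0$ be a set of $N+1$ points of $\mP^1(K)$ with $\hh_\phi\le\epsilon\,\hm(\phi)$. Move three of them to $0,1,\infty$, and let $f$ be the resulting conjugate of $\phi$. By Lemma \ref{lem:normal},
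\begin{equation}\label{eqn:comparable}
C^{-1}\hm(\phi)\le H\le C\hm(\phi).
\end{equation}
By increasing $\hm_0$, we may thus take $H$ as large as we wish in terms of $d,D,q$. Theorem \ref{thm:ingram} then gives $\hcrit(f)\ge c_1H$, with $c_1=c_1(d)>0$.

We first control the discriminant. Replace $K$ by the subfield generated by the ratios of the coefficients of $f$ and by the finite points of $\Sigma_0$. By \eqref{eqn:htdiff}, each of these numbers has height at most $CH$. Some $\lfloor\log_2D\rfloor$ or fewer of them already generate $K$. A linear combination of those, with integer coefficients bounded in terms of $D$, is a primitive element $\beta$ of height $O_{d,D}(H)$. Since $\Delta(\Q(\beta))\le2(D-1)h(\beta)+\log D$ by \cite{Sil84}, we have
\begin{equation}\label{eqn:disc}
\Delta(K)=O_{d,D}(H).
\end{equation}

Next we control the archimedean places. Let $B$ be as in Proposition \ref{prop:cover}, and let $\eta=1/(4B)$. Color each pair $\{x,y\}\subset\Sigma_0$ by the vector
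\[\left(\left\lfloor\frac{-\log[x,y]_v}{\eta H}\right\rfloor\right)_{v\mid\infty}.\]
By \eqref{eqn:liouville}, we have $0\le-\log[x,y]_v\le CDH$, so the number of colors is bounded in terms of $d,D,q$. Let $k$ be the largest integer with $kd^k\le q$, and let $M$ be as in Proposition \ref{prop:tuple}. If $N$ is large enough, Ramsey's theorem gives a subset $\Sigma\subset\Sigma_0$ of at least $M$ points, all of whose pairs have the same color. Every cross-ratio $t$ of four points of $\Sigma$ then satisfies $\log|t|_v\le2\eta H$ at all archimedean $v$.

By \eqref{eqn:comparable}, we can choose $\epsilon$ so that $\epsilon\,\hm(\phi)\le H/M$. Proposition \ref{prop:tuple} then yields a tuple $\z$ of points of $\Sigma$ with
\[\psi(\z)\ge(c_1k-C)H,\qquad\rad(S(\z))\le CH,\qquad m_\infty(\z)\le\frac H{2B}.\]
Here $C$ and $c_1$ depend only on $d$, while $k\gg_d\log g$. So once $q$ is large in terms of $d$, there is a $c_2=c_2(d)>0$ with
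\[\psi(\z)\ge c_2H\log g\ge H.\]

Let $X/L$ be the curve of Proposition \ref{prop:cover}. For $H$ large, \eqref{eqn:covera}--\eqref{eqn:coverc} and \eqref{eqn:disc} give
\[\Delta(L)+\rad(X/L)=O_{d,D}(H),\qquad h_F(X)\ge\frac g{20}\,\psi(\z),\qquad\delta(X)\le2\psi(\z).\]
Together with \eqref{eqn:comparable}, these are the inequalities \eqref{eqn:curve}.
\end{proof}

Latt\`es maps have critical height zero, and must be handled through their elliptic curves. For this we need the fact, due to Parshin and Moret-Bailly \cite{Parshin,MB90}, that our hypotheses imply a weak form of Szpiro's conjecture. We recall the argument, to show that it applies to the forms of the conjectures stated here.

\begin{lem}\label{lem:szpiro}
Assume Conjecture \ref{conj:P} or Conjecture \ref{conj:A}. Then every elliptic curve $E/K$, with conductor $\mathfrak f$, satisfies $h(j_E)\ll_K1+\log\Norm\mathfrak f$.
\end{lem}

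\begin{proof}
Fix a Kodaira fibration $\mathcal X\to W$ over a number field, that is, a smooth non-isotrivial family of curves of genus at least $2$ over a smooth projective curve. The function $P\mapsto h_F(\mathcal X_P)$ is an ample height on $W$. The fibers have bounded $\delta$, and have good reduction outside a fixed finite set of primes. They become semistable on adjoining the $15$-torsion of their Jacobians. So either conjecture gives $h_F(\mathcal X_P)\ll1+\Delta(\Q(P))$ for points $P$ of bounded degree.

Choose a Belyi map $W\to\mP^1$, and let $P$ lie above a Legendre parameter $t\in K(E[2])$ of $E$. Away from $2\mathfrak f$, the extension $K(E[2])/K$ is unramified and $t$, $1-t$ are units. By the Chevalley--Weil theorem, $K(P)/K$ is unramified outside $\mathfrak f$ and a fixed finite set of places. It also has bounded degree. Hence $\Delta(\Q(P))\ll_K1+\log\Norm\mathfrak f$. The same bound follows for $h_F(\mathcal X_P)$, then for $h(t)$, and then for $h(j_E)$.
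\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We begin with maps of bounded height. Suppose that $\hm(\phi)\le\hm_1$ and $[K:\Q]\le D$, and that at least three points of $\mP^1(K)$ have $\hh_\phi\le\hm(\phi)$. By Lemma \ref{lem:normal} and \eqref{eqn:htdiff}, all such points have bounded height in a suitable coordinate over $K$. By Northcott's theorem, their number is bounded in terms of $d,D,\hm_1$. Thus \eqref{eqn:main} holds for all maps of bounded height, whether Latt\`es or not.

Now let $\phi$ be non-Latt\`es, with $\hm(\phi)\ge\hm_0$. Suppose that \eqref{eqn:main} fails for the $\epsilon$ and $N$ of Theorem \ref{thm:curve}, and let $X/L$ be the resulting curve. Under Conjecture \ref{conj:A}, \eqref{eqn:curve} gives
\[\left(1-\frac a{c\log g}\right)h_F(X)\le b.\]
Under Conjecture \ref{conj:P}, we also use Noether's formula $12h_F(X)=\omega^2(X)+\delta(X)+O(g)$ \cite{Fal84,MB89}, and obtain
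\[\left(12-\frac{40(1+a_2)}g-\frac{2a_1}{c\log g}\right)h_F(X)\le b+O(g).\]
The constant $c$ does not depend on $q$. We may therefore fix $q$ in advance, in terms of $d$ and $D$, so that the relevant factor in parentheses is at least $1/2$. As $[L:\Q]$ is bounded, it follows that $h_F(X)$ is bounded in terms of $d$ and $D$. By \eqref{eqn:curve}, so is $\hm(\phi)$. In view of the first paragraph, \eqref{eqn:main} holds for all non-Latt\`es maps after increasing $N$.

Preperiodic points have canonical height zero, so this proves Conjecture \ref{conj:ubc} for non-Latt\`es maps. For Latt\`es maps, Conjecture \ref{conj:ubc} is a known consequence of Merel's theorem \cite[\S6.7]{SilADS}.

We turn to Conjecture \ref{conj:lang}. Let $\alpha\in\mP^1(K)$ have infinite orbit. If \eqref{eqn:main} holds for $\phi$, then one of the distinct points $\alpha,\phi(\alpha),\dots,\phi^N(\alpha)$ has canonical height greater than $\epsilon\,\hm(\phi)$. Hence $\hh_\phi(\alpha)\ge\epsilon d^{-N}\hm(\phi)$, and in particular
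\begin{equation}\label{eqn:lang}
\hh_\phi(\alpha)\gg_{d,K}\hm(\phi).
\end{equation}

We must still prove \eqref{eqn:lang} for Latt\`es maps of large height. Outside finitely many conjugacy classes, a Latt\`es map of degree $d$ is flexible \cite{Milnor}. Over $\overline K$, it is then induced on $E_0/\{\pm1\}$ by a map $P\mapsto nP+P_0$, where $E_0$ is an elliptic curve, $n^2=d$ and $2P_0=0$. Its postcritical set consists of the four branch points. Writing $E_0$ in Legendre form shows that $\hm(\phi)\ll_d1+h(j_{E_0})$.

The postcritical set is cut out by a binary quartic $Q$ over $K$, and $Q(\tilde\alpha)\ne0$. The genus one curve $y^2=Q(\tilde\alpha)Q(\tilde x)$ has two $K$-rational points above $\alpha$. Their difference is a $K$-rational point $R$ on its Jacobian $E$. Over $\overline K$, we can identify this curve with $E_0$ so that the two points become $\pm P$, and $R$ becomes $2P$. Hence
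\[\hh_E(R)=4\hh_{E_0}(P)=2\hh_\phi(\alpha)>0.\]
The minimal discriminant $\mathfrak D$ and the conductor $\mathfrak f$ of $E/K$ satisfy
\[\log\Norm\mathfrak f\le\log\Norm\mathfrak D\ll_Kh(j_E)+\log\Norm\mathfrak f.\]
By Lemma \ref{lem:szpiro}, the Szpiro ratio of $E/K$ is therefore bounded in terms of $K$. The theorem of Hindry and Silverman \cite{HS} then says that $\hh_E(R)\gg_K\log\Norm\mathfrak D$. By Lemma \ref{lem:szpiro} again, $\log\Norm\mathfrak D\gg_{d,K}\hm(\phi)$ once $\hm(\phi)$ is large. This proves \eqref{eqn:lang} in all cases.

Finally, apply Lemma \ref{lem:normal} to the points $\alpha,\phi(\alpha),\phi^2(\alpha)$. The resulting map $f$ is conjugate to $\phi$ over $K$, so the definition of the minimal resultant gives
\[\frac{\log\Norm_{K/\Q}\mathfrak R_\phi}{[K:\Q]}\le\sum_{v\nmid\infty}n_v\lambda_v\le H(f)\le C\bigl(\hm(\phi)+\hh_\phi(\alpha)\bigr).\]
By \eqref{eqn:lang}, the right side is $\ll_{d,K}\hh_\phi(\alpha)$. This proves Conjecture \ref{conj:lang}.
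\end{proof}

\end{document}
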